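# Resolution of singularities of codimension one foliations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a codimension one foliation on a smooth complex algebraic variety, or a germ of holomorphic codimension one foliation on $(\mathbf C^n,0)$, can be transformed into a foliation with simple singularities by finitely many blow-ups with smooth centres lying over its singular set. This was known for $n=2$ (Seidenberg) and $n=3$ (Cano).

## 1. Introduction

Déserti and Cerveau [DC] study codimension one foliations generated by Lie algebras of vector fields. They point out that in dimension three the abelian ones are the local models that remain after reduction of singularities. We prove that such a reduction exists in every dimension.

Call $(\lambda_i)$ *nonresonant* if $\sum n_i\lambda_i\ne0$ for all nonnegative integers $n_i$, not all zero. Let $E$ be a simple normal crossings (snc) divisor. Following [Ca], a codimension one foliation is *simple and adapted to $E$* at a point if, in some formal coordinates $x_1,\dots,x_n$ and for some $1\le r\le n$, it is defined by

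$$\sum_{i=1}^r\lambda_i\frac{dx_i}{x_i},\qquad(\lambda_1,\dots,\lambda_r)\text{ nonresonant},\tag{A}$$

or by

$$\sum_{i=1}^kp_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{i=2}^r\lambda_i\frac{dx_i}{x_i},\qquad(\lambda_{k+1},\dots,\lambda_r)\text{ nonresonant},\tag{B}$$

and $E$ is a union of coordinate hyperplanes containing all but at most one of $x_1=0,\dots,x_r=0$. In (B), $1\le k\le r$, the $p_i$ are positive integers without common factor, and $\psi(0)=0$. Regular points are the case $r=1$.

**Theorem.** *Let $\mathcal F$ be an algebraic codimension one foliation on a smooth complex variety $X$, or a germ of holomorphic codimension one foliation on $X=(\mathbf C^n,0)$. Let $D\subsetneq X$ be a closed algebraic (respectively analytic) subset containing $\operatorname{Sing}\mathcal F$. There is a finite composition $\pi:Y\to X$ of blow-ups with smooth centres lying over $D$ such that $E=\pi^{-1}(D)$ is an snc divisor and $\pi^{-1}\mathcal F$ is simple and adapted to $E$ at every closed point of $Y$ (respectively every point of $\pi^{-1}(0)$).*

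Simple singularities are canonical [CS, Lemma 2.9]. The vector fields annihilating (A) or (B) have a basis of $n-1$ commuting fields. Hence:

**Corollary.** *Every codimension one foliation on a complex projective variety has a smooth projective model on which it has canonical singularities, has locally free tangent sheaf, and is formally generated at each point by an abelian Lie algebra.*

**Previous results.** The theorem is due to Seidenberg [S] in dimension two. In dimension three it is due to Cano [Ca], after Cano–Cerveau [CC] in the nondicritical case. In higher dimension the following were known:

- the passage from presimple to simple singularities [F];
- local uniformization along rank one valuations with trivial residue extension [CF];
- resolution of generalized hypersurfaces [FMN];
- resolution by orbifolds of Darboux integrable foliations [ABTW], and of pull-backs of simple foliations or of foliations in dimension at most three [BS].

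The general problem is stated as open in [F] and [CF]. Our resolution is not functorial. Unlike [Ca], we do not claim that all centres are invariant.

**Method.** Sections 2–4 prove local uniformization along every valuation, after a finite field extension. Section 5 uses compactness of the space of valuations to find one model dominating these local solutions. On that model, Section 6 finds at each point a formal function that has the same order as the defining form along every arc. Section 7 resolves these functions.

The valuative framework comes from Zariski [Z] and [CF], and the induction on rank is in the spirit of [NS]. The weight vector adapts the invariants of [ATW] and [McQ] to differential forms. The treatment of exceptional slopes resembles the Newton polygon method of [GS]. Globalizing through a property that survives further blow-ups has a precedent in [Ke]. Resolving a foliation through its separatrices goes back to [CLS].

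**Conventions.** Let $\Lambda=\mathbf C$ in the algebraic case. In the local case let $\Lambda=\mathbf C\{z_1,\dots,z_n\}$ and $X=\operatorname{Spec}\Lambda$. A *variety* is an integral separated $\Lambda$-scheme of finite type. After compactifying, we assume that $X$ is proper over $\Lambda$, and that $n\ge2$. Its function field is $K$. A *model* is a proper birational $Y\to X$. Closed points of models have residue field $\mathbf C$.

We write $\Omega$ for Kähler differentials, universally finite ones in the local case [Ku]. At a regular point with parameters $x_i$ and residue field $\kappa$, it is free on the $dx_i$ and some $du_l$ inducing a basis of $\Omega_\kappa$. The kernel of $d$ on $\kappa$ is $\mathbf C$, and $\Omega_\kappa\to\Omega_{\kappa'}$ is injective for finitely generated $\kappa'/\kappa$. A *generator* of $\mathcal F$ is a nonzero rational 1-form $\omega$ defining it, so $\omega\wedge d\omega=0$. A prime divisor is invariant exactly when some generator has a logarithmic pole with nonzero residue along it. This condition is unaffected by finite extensions and by completion.

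We use Hironaka's resolution and principalization [H], and the following result.

**Temkin's theorem** [T, §1.1]. *Given an ordered list of Cartier divisors on a regular quasi-excellent noetherian $\mathbf Q$-scheme, there is a sequence of blow-ups with regular centres, lying over the locus where the list is not snc, after which the transformed divisors and the exceptional divisors form an snc list. The sequence is functorial for regular morphisms.*

## 2. Presimple points

Let $(R,\mathfrak m,\kappa)$ be the local ring of a regular point, not necessarily closed. Let $(s,x)$ be regular parameters, with $s=(s_1,\dots,s_r)$. Forms logarithmic along $s_1\cdots s_r=0$ have the basis $\sigma_j=ds_j/s_j$, $dx_i$, $du_l$. The common kernel of the derivations killing the $u_l$ is a coefficient field, so $\widehat R=\kappa[[s,x]]$. Put
$$V=\bigoplus_j\kappa\sigma_j\oplus\Omega_\kappa .$$

For a logarithmic form $\omega$, let $b_j$ be the coefficient of $\sigma_j$. Write $\bar\omega$ for the reduction of $\omega$ modulo $(s)$, and $\omega(0)$ for its reduction modulo $\mathfrak m$. The $V$-component of $\omega(0)$ is the *constant term* of $\omega$.

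Whenever variables have weights, **$dx_i$ has the weight of $x_i$, and $V$ has weight zero**. Thus $d$ preserves weights, and the lowest-weight part of an integrable form is integrable. The *order* of a form is its lowest weight when all variables have weight one.

Contracting $\omega\wedge d\omega=0$ with $s_j\partial_{s_j}$ gives
$$b_j\,d\omega\equiv db_j\wedge\omega\pmod{s_j}.\tag{1}$$

**Lemma 2.1.** *Let $\omega$ be an integrable formal logarithmic form.*

*(a) If its constant term is a nonzero element of $\Omega_\kappa$, then $\omega$ has no poles.*

*(b) Suppose its constant term is zero. Write $\omega=g\,dx_1+x_1\beta+\alpha$, where $\alpha=\omega|_{x_1=0}$ and $\beta$ has no $dx_1$ term. Let $e$ be the constant term of $\beta$, and $-\mu_j$ its $\sigma_j$-coefficient. If $g(0)=1$, then $\mu\in\mathbf C^r$. If either*
$$g(0)=0,\ e\ne0,\qquad\text{or}\qquad g(0)=1,\ \mu\notin\mathbf N^r\setminus\{0\},$$
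*then adding to $x_1$ a series in the other variables makes $\alpha=0$, without changing $g(0)$ or $e$.*

*Proof.* (a) Let $e$ be the constant term. If $b_j\not\equiv0\pmod{s_j}$, let $b$ be its lowest homogeneous part modulo $s_j$, of degree $N\ge1$. By (1), $b\,de=db\wedge e$. Contracting with the Euler field gives $0=Nbe$, a contradiction.

(b) Let $\alpha_N$ be the lowest part of $\alpha$, of order $N\ge1$. (If $\alpha=0$, take $\alpha_N=0$ and any $N$.) Give $x_1$ weight $N$. The lowest-weight part $g(0)dx_1+x_1e+\alpha_N$ is integrable. The $dx_1$ terms of this condition give
$$g(0)(x_1\,de+d\alpha_N)+e\wedge\alpha_N=0.$$
If $g(0)=0$ and $e\ne0$, then $\alpha_N=pe$ with $p$ homogeneous of degree $N$.

If $g(0)=1$, then $de=0$, so $\mu\in\mathbf C^r$. Also $d_e\alpha_N=0$, where $d_e=d+e\wedge$. This operator preserves multidegrees. In multidegree $(a,c)$ in the variables $(s,x_{>1})$, its anticommutators with contraction by $s_j\partial_{s_j}$ and by $x_i\partial_{x_i}$ are the scalars $a_j-\mu_j$ and $c_i$. One of these is nonzero by hypothesis. So $\alpha_N=dp+pe$ with $p$ homogeneous of degree $N$.

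In both cases, replacing $x_1$ by $x_1+p$ raises the order of $\alpha$. Iterate. ∎

As in [CF], call an integrable logarithmic form *presimple* if $\omega(0)\ne0$ or $db_j(0)\ne0$ for some $j$. This depends only on the divisor, and it is preserved by multiplication by units.

**Lemma 2.2.** *If $\omega$ is an integrable logarithmic form over $R$ and $\bar\omega$ has order at most one, then $\omega/h$ is presimple for some $h\in R$.*

*Proof.* If $\omega$ is not presimple, then $\omega(0)=0$ and, after reordering, $\bar\omega$ has a term $x_1e$ with $0\ne e\in\Omega_\kappa$. By Lemma 2.1(b), formally $\omega=g\,dx_1+x_1\beta$ with $g(0)=0$. Apply Lemma 2.1(a) to $\omega/x_1$, adding $x_1=0$ to the divisor. It shows that $x_1$ divides $\omega$. So the coefficient ideal of $\omega$ has height one in $\widehat R$, hence in $R$, and $\omega=h\omega'$ with $h\in\mathfrak m$. Then $\bar\omega'$ has order zero. ∎

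Contracting (1) with $s_k\partial_{s_k}$ gives $b_jdb_k\equiv b_kdb_j\pmod{(s)}$. Hence $b_j\equiv\lambda_jb\pmod{(s)}$ for some $\lambda\in\mathbf C^r$ and $b\in R$. A presimple form is of one of three kinds.

- **I.** Some $b_j(0)\ne0$. Then $\lambda\ne0$ and $b(0)\ne0$.
- **II.** All $b_j(0)=0$ and $\omega(0)\ne0$. By (1), $db_j(0)=-\mu_j\omega(0)$. By Lemma 2.1, $\mu\in\mathbf C^r$, and $\mu=0$ if the constant term is nonzero.
- **III.** $\omega(0)=0$. Then $\lambda\ne0$ and $db(0)\ne0$.

Let $M$ be zero or a Laurent monomial $s^a$. Consider all $\mathbf n\in\mathbf Z_{>0}^r$, subject to $\langle a,\mathbf n\rangle>0$ if $M=s^a$. Call $(\omega,M)$ *final* if $\omega$ is presimple and

- for kinds I and III, $\langle\lambda,\mathbf n\rangle\ne0$ for all these $\mathbf n$;
- for kind II, $\mu\notin\mathbf N^r\setminus\{0\}$ and $\langle\mu,\mathbf n\rangle\notin\mathbf Q_{>0}$ for all these $\mathbf n$.

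An *arc* at a point with residue field $\mathbf C$ is a morphism $\gamma$ from $\operatorname{Spec}\mathbf C[[t]]$ centred there. Define
$$\operatorname{ord}_\gamma\omega=\operatorname{ord}_t\,(t\,\gamma^*\omega/dt).$$
Like the order of a function, it is multiplied by $k$ under $t\mapsto t^k$.

**Lemma 2.3.** *Let $(\omega,M)$ be final at a point $\eta$.*

*(a) It is final at every point of a dense open subset of $\overline{\{\eta\}}$.*

*(b) If $\kappa=\mathbf C$, there is $f\in\widehat R$ with $\operatorname{ord}_\gamma\omega=\operatorname{ord}_\gamma f$ for every arc at $\eta$ that is not contained in the divisor and has $\operatorname{ord}_\gamma M>0$.*

*(c) Suppose a noninvariant divisorial valuation $v$, possibly of a finite extension, is centred at $\eta$ and has $v(M)>0$. Then $\omega$ has no poles at $\eta$ and has nonzero image in $\Omega_\kappa$.*

*Proof.* (a) The kind and the constants $\lambda$ or $\mu$ persist on a dense open subset.

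For (b) and (c), first suppose that $\omega$ is of kind II with nonzero constant term. Then $\kappa\ne\mathbf C$, and (c) is Lemma 2.1(a).

Otherwise put $f=1$ for kind I. For kinds II and III, let $f$ be the coordinate $x_1$ given by Lemma 2.1(b), after reordering and scaling the $x_i$. Then $\omega/f$ is logarithmic along $fs_1\cdots s_r=0$. Let $\mathbf n$ be the vector of orders of the $s_j$ along the arc or valuation. If $f$ does not pull back to zero, the residue of $\omega/f$ is a nonzero multiple of $\langle\lambda,\mathbf n\rangle$ for kinds I and III, and is $\operatorname{ord}f-\langle\mu,\mathbf n\rangle$ for kind II. So it is nonzero. If $f$ pulls back to zero, so does $\omega$, which cannot happen for $v$. This proves (b), and it shows that no $v$ as in (c) exists in these cases. ∎

## 3. Weights of a differential form

In this section forms are combinations of the $dx_i$ and $V$ with coefficients in $\kappa[[x]]$, as $\bar\omega$ is. Vector fields and changes of variables are $\kappa$-linear. Weights of variables are positive rationals. Setting a variable to zero includes setting its differential to zero.

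A vector field $\xi$ is *characteristic* for $\phi$ if $i_\xi\phi=0$ and $i_\xi d\phi=0$. Such fields are closed under brackets. A homogeneous form of weight one is *rigid* if it has no nonzero homogeneous characteristic field of negative weight. It is *stable* if, for every $\theta$, setting the variables of weight $<\theta$ to zero gives a form that is rigid in the remaining variables. The zero form in no variables is stable. Both notions are preserved by algebraic extensions of $\kappa$.

**Lemma 3.1.** *Let $\chi(y,z)$ be homogeneous of weight one, with $\chi(y,0)$ rigid.*

*(a) No nonzero homogeneous field $\sum p_i(y,z)\partial_{y_i}$ of negative weight is characteristic for $\chi$.*

*(b) Suppose all the $z$ have the same weight $\theta$, smaller than the weights of the $y$. Let $\mathfrak n$ be the space of characteristic fields of weight $-\theta$. There is a partition $z=(z',z'')$ such that $\xi\mapsto\xi(z'')$ is an isomorphism $\mathfrak n\to\kappa^{\#z''}$. For any such partition there is a homogeneous change of variables, fixing $z''$ and trivial modulo $(z'')$, after which $\chi$ involves only $(y,z')$ and is rigid in these variables.*

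*Proof.* (a) Take the part $\sum z^c\xi_c$ of lowest degree in $z$ of such a characteristic field. Each $\xi_c$ has negative weight and is characteristic for $\chi(y,0)$, so it is zero.

(b) By (a), $\xi\mapsto\xi(z)$ is injective on $\mathfrak n$, which gives the partition. Choose the basis of $\mathfrak n$ with $\xi_i(z''_j)=\delta_{ij}$. Its brackets have no $\partial_z$ component, so they vanish by (a). The $\xi_i$ are locally nilpotent. Replace each variable $T$ among $(y,z')$ by $\sum_c(-z'')^c\xi^c(T)/c!$. Now $\xi_i=\partial_{z_i''}$, so $\chi$ does not involve $z''$.

Consider a homogeneous characteristic field of negative weight in the variables $(y,z')$. If its weight is $-\theta$, it lies in $\mathfrak n$ and kills $z''$. Otherwise it has no $\partial_{z'}$ component, and (a) applies. In both cases it is zero. ∎

Let $w=(w_1\ge\dots\ge w_k>0,0,\dots,0)$ with $k\ge1$, and let $w^\varepsilon$ be obtained by replacing the zeros by $\varepsilon$. A form has *type* $(\phi,w)$ if $\phi(x_1,\dots,x_k)$ is stable for the weights $w_i$ and, for every small rational $\varepsilon>0$, there are coordinates in which the form is $\phi$ plus terms of $w^\varepsilon$-weight $>1$. Its order is then $1/w_1$. We compare the vectors $w$ lexicographically. We do not need uniqueness of the type.

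**Lemma 3.2.** *Every nonzero form $\psi$ of positive order has a type. In a fixed number of variables, there is no infinite strictly increasing sequence of weight vectors of types.*

*Proof.* We describe a *freezing procedure*. A state consists of frozen variables $y$, with fixed weights, and free variables $z$, with a common smaller weight $\theta$. We require that $\psi$ has weight $\ge1$ and that the weight-one part $\phi$ of $\psi(y,0)$ is stable. Initially all variables are free and $\theta=1$.

Lower $\theta$ as far as possible while keeping $\psi$ of weight $\ge1$. Stop if it reaches zero or there are no free variables. Otherwise $\theta=(1-\tau)/N$, where $N$ is a positive integer and $\tau<1$ is the weight of a monomial in $y,dy$. Apply Lemma 3.1(b) to the weight-one part of $\psi$, and freeze $z'$ with weight $\theta$. The weight of $z''$ can now be strictly lowered, which gives a new state.

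After the last freezing, $\phi$ no longer changes, and $\theta$ reaches or tends to zero. This gives a type.

For the second assertion, suppose $w_i>0$ is the first occurrence of its value. By stability, some term of $\phi$ involves a variable of weight $w_i$ and none of smaller weight. So $Nw_i=1-\sum_{j<i}N_jw_j$ with integers $N\ge1$ and $N_j\ge0$. For fixed $w_1,\dots,w_{i-1}$, these values contain no infinite increasing sequence. ∎

Fix a stable $\phi$ with weights $w$, and fix $0<\varepsilon<w_k$. Use the weights $w^\varepsilon$. Let $U$ be the unipotent group of changes of variables
$$y_i=x_i+(\text{polynomial with all terms of weight}<w_i)\quad(i\le k),\qquad y_i=x_i\quad(i>k).$$

**Lemma 3.3.** *Let $\psi=\phi+(\text{terms of weight}<1)$. Then $\psi$ has order zero, or it has a type with weight vector $w'>w$, or $\psi=\phi(y)$ for some $y\in U$ vanishing at the origin.*

*Proof.* Exclude the first two cases and run the freezing procedure on $\psi$. We show inductively that all changes can be taken in $U$, so that $\psi$ keeps its shape, and that variables are frozen with their weights $w_i$, in order. Let $\theta_*$ be the largest $w^\varepsilon$-weight of a free variable, and $\theta$ the lowered weight. Let $y$ denote the frozen variables.

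If $\theta>\theta_*$, nothing is frozen, since otherwise $w'>w$. The change then adds to the frozen variables elements of the ideal of the free ones. These have smaller $w^\varepsilon$-weight, so the change is in $U$. There are finitely many such steps.

If $\theta\le\theta_*$ and $\theta_*>\varepsilon$, let $z'$ be the free variables of $w^\varepsilon$-weight $\theta_*$, and $z''$ the others. The rigid form $\phi(y,z',0)$ involves $z'$, so $\theta=\theta_*$. By Lemma 3.1(a), with $(y,z')$ in place of $y$, the map $\mathfrak n\to\kappa^{\#z''}$ is injective. If it were not surjective, more than $\#z'$ variables would be frozen, giving $w'>w$. So we can freeze exactly $z'$ by a change trivial modulo $(z'')$. This change is in $U$.

Eventually $\theta\le\theta_*=\varepsilon$, or no free variable remains. Then $\psi$ has no terms of weight $<1$, so it equals $\phi$ in the current coordinates. ∎

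Let $\mathcal E=\sum w_i^\varepsilon x_i\partial_{x_i}$. For $\zeta\in\bigoplus\mathbf Q\sigma_j$ put
$$\phi^\zeta=\phi+(i_{\mathcal E}\phi)\,\zeta .$$
If $m$ is a monomial in $s$ and $\zeta=dm/m$, the substitution $x_i=m^{w_i^\varepsilon}x_i'$ turns $\phi(x)$ into $m\,\phi^\zeta(x')$.

**Lemma 3.4.** *The form $\phi^\zeta$ is stable. If $\phi$ is integrable, then outside a finite set of "exceptional" $\zeta$, only the identity of $U$ fixes $\phi^\zeta$, even over $\bar\kappa$.*

*Proof.* Let $\xi$ be homogeneous of weight $-\tau<0$ with $L_\xi\phi^\zeta=0$. Put $h=i_\xi\phi=i_\xi\phi^\zeta$. Since $[\xi,\mathcal E]=\tau\xi$,
$$L_\xi\phi+(i_{\mathcal E}L_\xi\phi+\tau h)\zeta=0.$$
Contracting with $\mathcal E$ gives $i_{\mathcal E}L_\xi\phi=0$. Therefore
$$L_\xi\phi=-\tau h\zeta.\tag{2}$$
In particular, if $h=0$ then $\xi$ is characteristic for $\phi$. Applying this to each truncation proves stability.

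Suppose a nontrivial element of $U$ fixes $\phi^\zeta$. A nonzero homogeneous component of its logarithm is a field $\xi=\sum_{i\le k}p_i\partial_{x_i}$ as above. By Lemma 3.1(a), $h\ne0$. Contracting $\phi\wedge d\phi=0$ with $\xi$ and using (2) gives
$$h\,d\phi-dh\wedge\phi=\tau h\,\zeta\wedge\phi.\tag{3}$$

There are finitely many possible $\tau$, and $h$ lies in the finite-dimensional space of polynomials of weight $1-\tau$. So it suffices to show, for fixed $\tau$, that polynomials $h_i$ belonging to distinct $\zeta_i$ are linearly independent.

Reduce (3) modulo $\Omega_\kappa$, so that its left side is $\bar\kappa$-linear in $h$. A shortest relation $\sum c_ih_i=0$ gives $(\sum c_ih_i\zeta_i)\wedge\phi=0$. Since $h\ne0$, the form $\phi$ has a nonzero $dx$ part. Thus $\sum c_ih_i\zeta_i=0$. A suitable component of $\sum c_ih_i(\zeta_i-\zeta_1)=0$ is then a shorter relation. ∎

## 4. Local uniformization

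Fix a point $\eta_0\in X\setminus D$. Let $\mathcal S$ be the strict henselization of $\mathcal O_{X,\eta_0}$, with algebraically closed residue field $L$. Let $\nu$ be a valuation of $L$ with a centre on $X$. By Abhyankar's inequality, its value group $\Gamma$ is a finite-dimensional $\mathbf Q$-vector space, and its residue field has finite transcendence degree over that of the centre.

Extend $\nu$ to $\mathcal S$ through $\mathcal S\to L$, allowing the value $\infty$. Let $\mathcal O_\nu\subset\mathcal S$ be the local ring of elements of value $\ge0$.

A *local model* is a regular local subring $R\subset\mathcal O_\nu$ that is dominated by $\mathcal O_\nu$ and essentially of finite type over $X$. A *chart* is a local model with regular parameters $(s,x)$ such that the $\nu(s_j)$ form a basis of $\Gamma$ and the residue field of $\nu$ is algebraic over $\kappa$. The $s_j$ are units of $\mathcal S$. We choose compatible roots of them, so that $s^a\in\mathcal S$ is defined for $a\in\mathbf Q^r$.

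We use a standard fact: finitely many positive elements of $\Gamma$ lie in the $\mathbf N$-span of a basis of positive elements. In rank one, surround the functional $\Gamma\to\mathbf R$ by a small rational simplicial cone, and divide the dual basis by a large integer. In general, apply induction to the quotient by the smallest nonzero convex subgroup $\Delta$. Lift the basis, subtract large elements of $\Delta$ from the lifts, and apply the rank one case to the resulting $\Delta$-components.

There are three operations on charts.

- **(E)** Add an element of the residue field of $\nu$ to $\kappa$ by an étale extension. This is possible inside $\mathcal O_\nu$ because $\mathcal S$ is henselian.
- **(M)** Replace $s$ by rational monomials $t$ in $s$, so that the $s_j$ and finitely many given $s^a$ of positive value become nonconstant ordinary monomials in $t$. This does not change $\kappa$, $V$, $x$ or $\bar\omega$.
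- **(S)** Substitute $x_i=m_ix_i'$ for some indices $i$, where $m_i$ is a nonconstant monomial in $s$ with $\nu(m_i)\le\nu(x_i)$. After (E), the new parameters are the $x_i'$ minus lifts of their residues.

In each case we adjoin the new elements and localize at the centre of $\nu$. For (M) and (S), the equations express distinct parameters of $R$ as monomials in the new variables and the other parameters, so the result is regular. It is generically finite over $R$, so it embeds in $\mathcal S$. The number of variables $x_i$ is unchanged.

**Proposition 4.1.** *There is a chart on which $\mathcal F$ has a presimple generator.*

*Proof.* We use induction on the rank of $\Gamma$. For $\Gamma=0$, take $\mathcal O_{X,\eta_0}$. Otherwise let $\Delta$ be the smallest nonzero convex subgroup, which is archimedean. Let $\nu_1$ be the valuation with group $\Gamma/\Delta$. On a local model for $\nu$, let $\mathfrak p$ denote the centre of $\nu_1$.

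*Step 1. We find a chart and a logarithmic generator $\omega$ with $\bar\omega\ne0$ and the following property.*

**(P)** The values of the $s_j\notin\mathfrak p$ span $\Delta$, and $\omega$ is presimple at $\mathfrak p$.

By induction, take a chart $R_1$ for $\nu_1$, with divisor $\prod s'_j=0$ and a presimple generator. Choose finitely many units of $R_1$ whose values span $\Delta$. Include enough units of value zero that the residue field of $\nu$ is algebraic over their residues and the residue field of its centre on $X$.

Realize $R_1$ as a local ring of a variety proper over $X$. Without changing that local ring, make this variety regular, make the chosen functions morphisms to $\mathbf P^1$, and make their divisors and those of the $s_j'$ have snc support. At the centre of $\nu$, the components not containing $\mathfrak p$ have equations $z_i$ whose values span $\Delta$.

Choose a positive basis of $\Delta$ whose $\mathbf N$-span contains the $\nu(z_i)$, and substitute $z_i=y_it^{a_i}$. Here the $t_j$ have that basis as values, $y_i=1$ for a maximal set of $z_i$ with independent values, and the other $y_i$ are new variables of value zero. As above, the result is regular. It is étale over $R_1$ at $\mathfrak p$. With $s$ consisting of $t$ and equations of the components through $\mathfrak p$, it is a chart. Clearing denominators outside $\mathfrak p$ gives (P).

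Let $\delta$ be the least value of a coefficient of $\omega$, or of $db_j$ with $s_j\in\mathfrak p$. Presimplicity at $\mathfrak p$ means that $\delta\in\Delta$. Both (P) and $\delta$ are preserved by (E) and by changes of the parameters $x$. They are also preserved by (M): the $t_i\notin\mathfrak p$ again span $\Delta$, and the coefficients $b_j$ along components through $\mathfrak p$ change by an invertible rational matrix. Property (P) is preserved by (S) when $\nu(m_i)\in\Delta$, since $R_{\mathfrak p}$ does not change. It is also preserved by dividing $\omega$ by a monomial with value in $\Delta$.

Expand $\omega=\sum s^a\omega_a(x)$. The exponents that occur have finitely many minimal elements, so one monomial $s^a$ has least value. By (P), this value lies in $\Delta$. Apply (M) and divide by $s^a$. Now $\bar\omega\ne0$.

*Step 2. If $\bar\omega$ has order at least two and type $(\phi,w)$, there is a chart with (P) whose reduced form has order zero or has a type with weight vector $w'>w$.*

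Here $w_1\le1/2$ and $\phi$ is integrable. Choose $\rho_1\in\Delta$, and then a small rational $\varepsilon>0$, with
$$(1-w_1)\rho_1>\delta,\qquad\varepsilon\rho_1<\nu(\mathfrak m),\qquad\varepsilon<w_k.$$
Approximating formal coordinates, choose parameters $x$ in $R$ such that $\bar\omega$ is $\phi$ plus terms of $w^\varepsilon$-weight $>1$.

For $0<\rho\in\Delta$, let $v_\rho$ give $s_j$ the weight $\nu(s_j)$ and $x_i$ the weight $\rho w_i^\varepsilon$. Call $\rho$ *allowed* if
$$\nu(x_i)\ge\rho w_i^\varepsilon\ \text{ for all }i,\qquad v_\rho(\omega)\ge\rho .$$
The second condition says that $\nu(s^a)\ge(1-\tau)\rho$ whenever $\omega$ has a term $s^a$ times a form in $x$ of weight $\tau<1$. Such terms have $a\ne0$, and they impose finitely many conditions. So small $\rho$ are allowed.

If $\rho$ is allowed, then $\nu\ge v_\rho$ on $R$. All coefficients of $\omega$ and of the $db_j$ then have value at least $(1-w_1)\rho$. Hence $\rho<\rho_1$.

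Take the largest allowed $\rho$. Let $m$ be the rational monomial in $s$ with $\nu(m)=\rho$, and put $\zeta=dm/m$. Since the $\nu(s_j)$ are independent, the part of $\omega$ of $v_\rho$-weight $\rho$ is
$$\Psi=\phi+\sum_{\tau<1}m^{1-\tau}\phi_\tau(x),\qquad\phi_\tau\text{ homogeneous of weight }\tau .$$
The substitution $x_i=m^{w_i^\varepsilon}x_i'$ turns $\Psi$ into $m\psi(x')$, where $\psi=\phi^\zeta+\sum\phi_\tau^\zeta$.

Let $c_i$ be the residue of $x_i'$. After (E), $c_i\in\kappa$. For $i>k$ we have $c_i=0$ by the choice of $\varepsilon$, so translation by $c$ is in $U$. Maximality of $\rho$ means that $\psi\ne\phi^\zeta$ or $c\ne0$. Apply Lemma 3.3 to $\psi$ at the point $c$, with $\phi^\zeta$ in place of $\phi$.

Suppose one of its first two cases holds. Use (M) to make ordinary monomials of the $m^{w_i^\varepsilon}$, and of the finitely many monomials of positive value that arise when generators of the module of forms of $v_\rho$-weight $>\rho$ are substituted and divided by $m$. Then apply (S). The form $\omega/m$ is logarithmic on the new chart, and its reduction is $\psi$ at $c$. Step 2 is complete in this case.

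In the remaining case $\psi=\phi^\zeta(y')$, with $y'\in U$ and $y'(c)=0$. Put $y_i=m^{w_i^\varepsilon}y_i'$. Then $\Psi=\phi(y)$, and $y_i-x_i$ is a polynomial in $x$ whose terms carry positive powers of $m$. We arrange that these powers are ordinary monomials.

- If $\zeta$ is exceptional, use (M).
- If $\zeta$ is not exceptional, $y'$ is unique by Lemma 3.4. Thus $\psi\ne\phi^\zeta$, since otherwise $y'=x'$ and $c=0$. Consequently
$$(1-\tau)\rho=\nu(s^a)\quad\text{for some }a\in\mathbf N^r\text{ and some monomial weight }\tau<1.\tag{4}$$
The characters of $\mathbf Q^r/\mathbf Z^r$ act on rational monomials, commute with $d$, and fix $\Psi$. By uniqueness they fix $y$. So the powers of $m$ in $y$ have integer exponents, which are nonnegative by (4). No change of $s$ is needed.

Lift the coefficients of $y$ to $R$ and take $y$ as the new parameters. This leaves $v_\rho$ and the $x_i$ with $i>k$ unchanged. Since $y\equiv x\pmod{(s)}$, it leaves the expression of $\bar\omega$ unchanged. Now the weight-$\rho$ part of $\omega$ is $\phi(y)$, and $\nu(y_i)>\rho w_i^\varepsilon$ for all $i$. Hence the largest allowed $\rho$ strictly increases. Repeat, with the same $\phi$, $\varepsilon$ and $\rho_1$.

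This cannot go on forever. Distinct $\rho$ give distinct $\zeta$, so only finitely many steps are exceptional. After them $s$ is fixed. Since $\Delta$ is archimedean, (4) then has only finitely many solutions $\rho<\rho_1$.

*Step 3.* By Lemma 3.2, Step 2 can be repeated only finitely often. So we reach a chart on which $\bar\omega$ has order at most one. Apply Lemma 2.2. ∎

**Proposition 4.2.** *There is a local model with a final pair $(\omega,M)$ such that $\omega$ generates $\mathcal F$ and $\nu(M)>0$.*

*Proof.* Start with Proposition 4.1. For kinds I and III, choose a $\mathbf Q$-linear map $\ell:\mathbf C\to\mathbf Q$ with $a=\ell(\lambda)\in\mathbf Z^r\setminus\{0\}$. Choose its sign so that $\nu(s^a)>0$, and take $M=s^a$.

Consider kind II. If $\mu\notin\mathbf Q^r$, do the same with $a=\ell(\mu)$ and $\ell(1)=0$. If $\mu=0$, take $M=0$. If $\mu\in\mathbf Q^r$ and $\nu(s^\mu)<0$, take a negative power of $s^\mu$. In the remaining case, (M) makes $\mu\in\mathbf N^r\setminus\{0\}$, and we use induction on $\sum\mu_j$.

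Choose $j$ with $\mu_j\ge1$. Since $db_j(0)=-\mu_j\omega(0)$, we may take $x_1=-b_j/\mu_j$ as a parameter. By (1), $dx_1\wedge\omega\equiv0\pmod{(x_1,s_j)}$. After dividing by a unit,
$$\omega=dx_1+x_1\beta+s_j\alpha,$$
where $\alpha$ and $\beta$ have no $dx_1$ term. The $\sigma_l$-coefficient of $\beta(0)$ is $-\mu_l$.

If $\nu(x_1)\ge\nu(s_j)$, apply (S) with $x_1=s_jx_1'$. Then $\omega/s_j=dx_1'+x_1'(\sigma_j+\beta)+\alpha$ is of kind I or II. In the second case, differentiating its $\sigma_l$-coefficients in $x_1'$ shows that $\mu_j$ has dropped by one and the other $\mu_l$ are unchanged.

If $\nu(x_1)<\nu(s_j)$, put $s_j=x_1t$ and add $x_1=0$ to the divisor. At the centre, the residues of $\omega/x_1$ along $x_1$, $t$ and the other $s_l$ are $1-\mu_j$, $-\mu_j$ and $-\mu_l$. They are nonpositive and not all zero, so $(\omega/x_1,0)$ is final. ∎

## 5. A global model

Say that $\mathcal F$ is *uniformized* at a point $\eta$ of a normal model $Y$ if the following holds. For some finite Galois extension $K'/K$, there is a point $\eta'$ over $\eta$ on the normalization $Y'$ of $Y$ in $K'$ such that:

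- $\mathcal O_{Y',\eta'}$ dominates a regular local subring, essentially of finite type over $X$, carrying a final pair $(\vartheta,M)$;
- $\vartheta$ generates $\mathcal F$, and $M\in\mathfrak m_{\eta'}$.

By conjugation this then holds for every $\eta'$ over $\eta$. So it holds at every point over $\eta$ of every higher normal model.

**Lemma 5.1.** *In the notation of Section 4, put $A=\mathcal O_{X,\eta_0}$. Every $h\in\mathcal O_\nu$ is a quotient $a/b$, where $a,b\in\mathcal S$ are integral over $A\cap\mathcal O_\nu$ and $\nu(b)=0$.*

*Proof.* Write $h=a_0/b_0$, with $a_0,b_0\in\mathcal S$ integral over $A$ and $b_0$ a unit of $\mathcal S$. Let $A'$ be the integral closure of $A$ in $K(a_0,b_0)$, and $\mathfrak n=A'\cap\mathfrak m_{\mathcal S}$. Let $O$ be the valuation ring of $\nu$ in $\kappa(\eta_0)$.

The valuation ring of $\nu$ in $A'/\mathfrak n$ is a localization of the integral closure of $O$. So there is $\bar b\in A'/\mathfrak n$ of value zero such that $\bar b$ and $\bar b\bar h$ are integral over $O$. Choose $c\in A'$ lying in all maximal ideals other than $\mathfrak n$, with $cb_0\equiv\bar b\pmod{\mathfrak n}$. All residues of $a=ca_0$ and $b=cb_0$ are integral over $O$. Hence their minimal polynomials have coefficients in $A\cap\mathcal O_\nu$. ∎

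**Proposition 5.2.** *There is a sequence of blow-ups $Y_0\to X$ with regular centres over $D$ such that $\mathcal F$ is uniformized at every point of $Y_0$.*

*Proof.* Let $\mathfrak j$ be the ideal of $D$, and $\nu$ a valuation of $K$ centred on $X$. Let $\Delta_0$ be the convex subgroup generated by $\nu(\mathfrak j)$. The coarsening of $\nu$ by $\Delta_0$ is centred at a point $\eta_0\notin D$. So $\nu$ induces a valuation of $\kappa(\eta_0)$, which we extend to $L$.

Take $R$ and $(\vartheta,M)$ from Proposition 4.2. Apply Lemma 5.1 to $M$ and to generators of an algebra of which $R$ is a localization. Let $g$ run through the finitely many coefficients of the resulting integral equations.

The ideal $\mathfrak d$ of denominators of $g$ on $X$ is trivial at $\eta_0$. Hence $\nu(\mathfrak d)\le N\nu(\mathfrak j)$ for some $N$. The ideal
$$I_g=\mathfrak d+g\mathfrak d+\mathfrak j^N$$
is trivial outside $D$. On a model where it is invertible, it is generated at the centre of $\nu$ by an element of $\mathfrak d$, because $\nu(g)\ge0$. So $g$ is regular there.

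Let $X_\nu$ be the normalized blow-up of $I_\nu=\prod I_g$, and let $p$ be the centre of $\nu$ on it. The elements $a,b$ of Lemma 5.1 are integral over $\mathcal O_{X_\nu,p}$. Take the integral closure of this ring in a finite extension inside $\operatorname{Frac}\mathcal S$ containing them. It lies in $\mathcal O_\nu$. Its localization at the centre dominates $R$ and has $M$ in its maximal ideal. By Lemma 2.3(a), and after taking a Galois closure, $\mathcal F$ is uniformized at all points of a dense open subset $C_\nu$ of $\overline{\{p\}}$.

The valuation rings of $K$ containing $\Lambda$ form a closed subset of the compact space $\{0,1\}^K$. Those centred in $C_\nu$ form an open neighbourhood of $\nu$ in it. Choose a finite subcover, and let $Y_0$ be a principalization of the product of the corresponding $I_\nu$. It dominates these $X_\nu$. Every point of $Y_0$ is the centre of a valuation, so it lies over one of the $C_\nu$. ∎

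## 6. The formal separatrix

In this section $Y$ is any regular model dominating $Y_0$, and $\omega$ is a regular local generator of $\mathcal F$ without zeros in codimension one.

**Proposition 6.1.** *If a noninvariant divisor over $Y$ is centred at $\eta$, then $\omega$ has nonzero image in $\Omega_{\kappa(\eta)}$.*

*Proof.* Take $Y'$, $\eta'$ and $\vartheta$ as in Section 5, and extend the divisorial valuation to a valuation $v$ centred at $\eta'$. By Lemma 2.3(c), $\vartheta$ is regular at $\eta'$ and nonzero in $\Omega_{\kappa(\eta')}$. Let $G$ be the inertia group of $\eta'$. The form $\Theta=\sum_{g\in G}g^*\vartheta$ has the same image in $\Omega_{\kappa(\eta')}$ as $|G|\vartheta$.

The quotient $Y'/G$ is étale over $Y$ at the image of $\eta'$. The invariant form $\Theta$ descends to it and has no poles in codimension one there. So $\Theta=h\omega$ with $h$ regular. Restricting this equality to $\kappa(v)$ shows that $\omega$ is nonzero in $\Omega_{\kappa(v)}$, hence in $\Omega_{\kappa(\eta)}$. ∎

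**Proposition 6.2.** *For each closed point $q\in Y$ there is a reduced nonunit $f_q\in\widehat{\mathcal O}_q$ such that*
$$\operatorname{ord}_\gamma\omega=\operatorname{ord}_\gamma f_q\quad\text{for every arc }\gamma\text{ at }q.\tag{5}$$
*It has the following properties.*

*(a) $df_q\wedge\omega\equiv0\pmod{f_q}$.*

*(b) The singular sets of $\{f_q=0\}$ and of $\mathcal F$ agree in $\operatorname{Spec}\widehat{\mathcal O}_q$.*

*(c) $f_q$ vanishes on every invariant divisor through $q$.*

*(d) If $\pi:Y_1\to Y$ is a higher regular model and $\pi(q_1)=q$ with $q_1$ closed, then $f_{q_1}$ and $\pi^*f_q$ have the same zero set.*

*Proof.* We use two facts about arcs. Those outside a given hypersurface are $t$-adically dense. An irreducible formal subvariety of positive dimension contains an arc outside any given proper closed subset.

Take $q'\in Y'$ and $\vartheta$ as in Section 5, and let $f$ be given by Lemma 2.3(b). Write $\omega=(h_1/h_0)\vartheta$ with $h_0\in\mathcal O_q$ and $h_1\in\mathcal O_{q'}$. The finite extension $\widehat{\mathcal O}_q\to\widehat{\mathcal O}_{q'}$ is étale, of some degree $\ell$, outside a hypersurface. An arc outside that hypersurface has $\ell$ lifts after a ramification in $t$. Put $F=\operatorname{Norm}(h_1f)/h_0^\ell$. Summing over the lifts gives
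$$\ell\cdot\operatorname{ord}_\gamma\omega=\operatorname{ord}_\gamma F$$
for all arcs outside some hypersurface. The left side is nonnegative, so $F$ has no polar component: arcs approaching a general arc in such a component would have negative order. Thus $F\in\widehat{\mathcal O}_q$, and by density the equality holds for all arcs.

Let $\gamma^*\omega=0$. In coordinates, take $e\in\mathbf C[[t]]^n$ and put $\gamma_N=\gamma+t^Ne$. Writing $a=\omega(e)$ along $\gamma$, we have
$$t\,\gamma_N^*\omega/dt=t^N\big(Na+ta'+t\,d\omega(e,\gamma')\big)+O(t^{2N}).\tag{6}$$
As $N\to\infty$, the bracket has bounded order unless $a=0$ and $d\omega(e,\gamma')=0$.

Let $g$ be a prime factor of $F$, of multiplicity $k$. Choose an arc in $g=0$ along which $F/g^k$ and the coefficient vectors of $dg$ and $\omega$ are nonzero. Choose a general constant $e$. Then $\operatorname{ord}_{\gamma_N}F=kN+O(1)$, while $\operatorname{ord}_{\gamma_N}\omega=N+O(1)$. So $k=\ell$. Hence $F=f_q^\ell$ with $f_q$ reduced, which proves (5). It is a nonunit because $\operatorname{ord}_\gamma\omega\ge1$.

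Comparing (6) with the Taylor expansion of $f_q$ shows that, along any arc in $f_q=0$,
$$df_q(e)=0\iff\omega(e)=0\ \text{ and }\ d\omega(e,\gamma')=0.\tag{7}$$
This gives (a), and it shows that singular points of $f_q$ are singular for $\mathcal F$.

Conversely, let $\gamma$ lie in $\operatorname{Sing}\mathcal F$. By (5) it lies in $f_q=0$. Let $\xi\in Y$ be the image of its generic point, with regular parameters $x_i$. By Lemma 2.2 with $r=0$, the form $\omega$ has order at least two at $\xi$. So $d\omega(\xi)$ is a combination of the $dx_i\wedge dx_j$. Since $\gamma^*x_i=0$, we get $d\omega(e,\gamma')=0$ for all $e$. By (7), $df_q$ vanishes along $\gamma$. This proves (b).

Part (c) follows from (5), applied to general arcs in the branches of the divisor.

For (d), write $\pi^*\omega=h\omega_1$, with $\omega_1$ having no zeros in codimension one. By (5), $\pi^*f_q$ and $hf_{q_1}$ have the same order on all arcs, so they differ by a unit. By Proposition 6.1, the components of $h=0$ are invariant. Now apply (c). ∎

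The functions $f_q$ were constructed one point at a time. We show that they glue along invariant divisors.

**Proposition 6.3.** *Let $Z\subset Y$ be a reduced invariant divisor. There is an effective Cartier divisor $S$ on the formal completion of $Y$ along $Z$ such that $Z+S$ has equation $f_q$ at every closed point $q\in Z$.*

*Proof.* Let $z$ be a local equation of $Z$, and write $f_q=zg_q$. It suffices to construct coherent ideals $\mathfrak a_N$ with $\mathfrak a_N\widehat{\mathcal O}_q=(g_q,z^N)$ for all closed $q\in Z$.

The ideal $(g_q,z^N)$ is trivial or a complete intersection. By Proposition 6.2(b), each of its associated primes $\mathfrak q$ is minimal over the generic point $\mathfrak p$ of a codimension two component of $\operatorname{Sing}\mathcal F$ contained in $Z$.

Fix such a component $\mathfrak p$ and put $B=\widehat{\mathcal O}_{Y,\mathfrak p}$. For any closed $q$ in this component and any prime $\mathfrak q$ minimal over $\mathfrak p\widehat{\mathcal O}_q$, let $B'$ be the completion of $(\widehat{\mathcal O}_q)_{\mathfrak q}$. The map $B\to B'$ is faithfully flat, and $\mathfrak m_BB'=\mathfrak m_{B'}$.

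*Claim: there is $f_{\mathfrak p}\in B$ with $f_{\mathfrak p}B'=f_qB'$ for all such $q$ and $\mathfrak q$.*

Starting from $\operatorname{Spec}\mathcal O_{Y,\mathfrak p}$, blow up all singular points of $\mathcal F$, and do this $k$ times. The resulting surface $T_k$ is a localization of a regular model. Apply Proposition 6.2(b),(d) at all closed points of that model over $q$. Reduced structures and singular loci commute with regular base change. So after base change to $B'$, the singular points of $\mathcal F$ on $T_k$ are exactly the singular points of the reduced total transform of the curve $C=\{f_q=0\}$.

These blow-ups therefore resolve $C$. For large $k$, its strict transform meets the exceptional divisor transversally, exactly over the set $P_k$ of singular points of $\mathcal F$ that are smooth points of that divisor. The set $P_k$ does not depend on $q$ or $\mathfrak q$.

On $T_k\times\operatorname{Spec}B$, choose a transversal curve germ at each point of $P_k$. Let $h_k\in B$ be an equation of the union of their images. For large $k$, it has the same multiplicity as $C$. By Noether's formula its intersection number with each branch of $C$ is at least $k$. So $h_k\to0$ in $B'/(f_q)$. Since the multiplicities agree, for each $N$ and all large $k$ we get
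$$(h_k)+\mathfrak m_{B'}^N=(f_q)+\mathfrak m_{B'}^N .$$
By faithful flatness, the ideals $(h_k)$ converge in $B$ to a principal ideal $(f_{\mathfrak p})$. This proves the claim.

Now intersect, over all $\mathfrak p$, the contractions to $\mathcal O_Y$ of the ideals $(f_{\mathfrak p}/z,z^N)$. Call the result $\mathfrak a_N$. The ideals $\mathfrak a_N\widehat{\mathcal O}_q$ and $(g_q,z^N)$ have their associated primes among the $\mathfrak q$, and they agree at each of them. So they are equal. ∎

## 7. Proof of the Theorem

**Resolving the separatrix.** After further blow-ups over $D$, assume that the preimage $E$ of $D$ in $Y_0$ is snc. For each intersection $E_I$ of components of $E$, including $E_\emptyset=Y_0$, take the zero set of the pull-back of $\omega$ to $E_I$. Let $Z_0\subset E$ be the union of these sets. Outside $Z_0$, the foliation is regular and transverse to all strata, so it is simple and adapted to $E$.

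Principalize the ideal of $Z_0$ by blow-ups over $Z_0$, keeping $E$ snc. Call the resulting model $Y$, and the reduced preimage of $Z_0$ in it $Z$. At each $\eta\in Z_0$, the form $\omega$ has zero image in $\Omega_{\kappa(\eta)}$. So $Z$ is invariant by Proposition 6.1. Let $S$ be given by Proposition 6.3.

For an affine open $\operatorname{Spec}A\subset Y$, let $\widehat A$ be its completion along $Z$. It is regular, and it is quasi-excellent by Gabber's theorem that adic completions of quasi-excellent rings are quasi-excellent [KS]. On $\operatorname{Spec}\widehat A$, consider the list consisting of the components of $E$ and the divisor $S$.

This list is snc away from $Z$. Indeed, at a point of $\operatorname{Spec}\widehat{\mathcal O}_q$ on $S$ and off $Z$, the form $df_q$ is a nonzero multiple of $\omega$ by Proposition 6.2(a),(b), and $\omega$ is transverse to the strata of $E$. These local checks suffice. A component of the non-snc locus not contained in $Z$ would meet $Z$. Such intersections glue to a closed subset of $Z$, which would then contain a closed point.

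Apply Temkin's theorem to each $\operatorname{Spec}\widehat A$. The restriction maps between these rings are regular, so the blow-up sequences are compatible. Their centres are reduced and lie over $Z$. They therefore come from regular closed subschemes of the successive blow-ups of $Y$.

We obtain a regular model, again written $Y$, with preimages again written $E$ and $Z$. The divisor $E$ is snc. By Proposition 6.2(d), at each closed $q\in Z$ there are formal coordinates with
$$f_q=x_1\cdots x_r,$$
in which $E$ is a union of coordinate hyperplanes. All but at most one of $x_1=0,\dots,x_r=0$ lie in $Z\subset E$.

**Normal form.** By Proposition 6.2(a), $\vartheta=\omega/f_q$ is logarithmic along $f_q=0$. Apply (5) to the arc $x_1=\dots=x_r=t$, with the other coordinates zero. It shows that some residue of $\vartheta$ is a unit, say the first. Divide by it, and write
$$\vartheta=\lambda+\sum_{c\in\mathbf N^n\setminus\{0\}}x^c\tau_c .$$
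Here a vector $\tau\in\mathbf C^n$ stands for $\sum\tau_i\,dx_i/x_i$. We have $\lambda_1=1$, $\lambda_i=0$ for $i>r$, and $(\tau_c)_1=0$.

Let $c$ be an exponent of least degree that occurs and is not proportional to $\lambda$. The coefficient of $x^c$ in $\vartheta\wedge d\vartheta$ is $\lambda\wedge c\wedge\tau_c$. So $\tau_c=a(c-c_1\lambda)$ for some $a\in\mathbf C$. Replacing $x_1$ by $x_1\exp(ax^c)$ and renormalizing removes this term and otherwise changes only terms of higher degree. It preserves every coordinate hyperplane. In the limit, all exponents that occur are proportional to $\lambda$.

If none occurs, $\vartheta$ has the shape (A). Otherwise $\lambda=p/p_1$ with $p\in\mathbf N^r$ primitive, and $p_1\vartheta=p+\tau(x^p)$ for a vector $\tau$ of series in one variable. Its components with $i=1$ or $i>r$ vanish. Integrability gives $\tau\wedge\tau'=0$, so $\tau$ is a scalar series times a constant vector. After reordering, this is the shape (B).

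**Nonresonance.** Suppose $\sum_{i\in I}n_i\lambda_i=0$ with positive integers $n_i$. Here $I$ is a nonempty subset of $\{1,\dots,r\}$ in case (A), or of $\{k+1,\dots,r\}$ in case (B).

If $I=\{i\}$, then $x_i$ divides $\omega$, which is impossible. So $|I|\ge2$, and the stratum $\{x_i=0:i\in I\}$ lies in $Z\cap\operatorname{Sing}\mathcal F$.

Consider its weighted blow-up with weights $n_i$. The ideals defining it exist on the formal completion along $Z$ and contain powers of the ideal of $Z$. So it is algebraic near $q$. The form $\vartheta$ pulls back to a nowhere vanishing logarithmic form, with residue zero along the exceptional divisor. This divisor is therefore noninvariant. Its centre lies in $\operatorname{Sing}\mathcal F$, which contradicts Proposition 6.1.

Hence $\mathcal F$ is simple and adapted to $E$ at every closed point. All blow-ups used to construct $Y$ had regular centres over $D$. ∎

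## References

[ABTW] D. Abramovich, A. Belotto da Silva, M. Temkin, J. Włodarczyk, *Principalization on logarithmically foliated orbifolds*, arXiv:2503.00926.

[ATW] D. Abramovich, M. Temkin, J. Włodarczyk, *Functorial embedded resolution via weighted blowings up*, Algebra Number Theory 18 (2024).

[BS] A. Belotto da Silva, C. Spicer, *On log canonical locally free foliations: local characterisation and relative resolution*, arXiv:2612.13506.

[Ca] F. Cano, *Reduction of the singularities of codimension one singular foliations in dimension three*, Ann. of Math. 160 (2004), 907–1011.

[CC] F. Cano, D. Cerveau, *Desingularization of non-dicritical holomorphic foliations and existence of separatrices*, Acta Math. 169 (1992), 1–103.

[CF] F. Cano, M. Fernández-Duque, *Truncated local uniformization of formal integrable differential forms*, arXiv:1808.09067.

[CLS] C. Camacho, A. Lins Neto, P. Sad, *Topological invariants and equidesingularization for holomorphic vector fields*, J. Differential Geom. 20 (1984).

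[CS] P. Cascini, C. Spicer, *MMP for co-rank one foliations on threefolds*, Invent. Math. 225 (2021); arXiv:1808.02711.

[DC] J. Déserti, D. Cerveau, *Feuilletages et actions de groupes sur les espaces projectifs*, Mém. Soc. Math. Fr. 103 (2005).

[F] M. Fernández-Duque, *Elimination of resonances in codimension one foliations*, Publ. Mat. 59 (2015), 75–97.

[FMN] P. Fernández-Sánchez, J. Mozo-Fernández, H. Neciosup, *On codimension one foliations with prescribed cuspidal separatrix*, arXiv:1306.4695.

[GS] D. Grigoriev, M. Singer, *Solving ordinary differential equations in terms of series with real exponents*, Trans. Amer. Math. Soc. 327 (1991).

[H] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero*, Ann. of Math. 79 (1964).

[Ke] K. Kedlaya, *Good formal structures for flat meromorphic connections, II: excellent schemes*, J. Amer. Math. Soc. 24 (2011).

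[KS] K. Kurano, K. Shimomoto, *Ideal-adic completion of quasi-excellent rings (after Gabber)*, Kyoto J. Math. 61 (2021).

[Ku] E. Kunz, *Kähler Differentials*, Vieweg, 1986.

[McQ] M. McQuillan, *Very functorial, very fast, and very easy resolution of singularities*, Geom. Funct. Anal. 30 (2020).

[NS] J. Novacoski, M. Spivakovsky, *Reduction of local uniformization to the rank one case*, in *Valuation Theory in Interaction*, EMS, 2014.

[S] A. Seidenberg, *Reduction of singularities of the differential equation $A\,dy=B\,dx$*, Amer. J. Math. 90 (1968).

[T] M. Temkin, *Functorial desingularization over $\mathbf Q$: boundaries and the embedded case*, Israel J. Math. 224 (2018); arXiv:0912.2570.

[Z] O. Zariski, *Local uniformization on algebraic varieties*, Ann. of Math. 41 (1940).
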